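\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{stheorem}{Theorem}[subsection]
\newtheorem{slemma}[stheorem]{Lemma}
\newtheorem{sproposition}[stheorem]{Proposition}
\newtheorem{sdefinition}[stheorem]{Definition}
\newtheorem{snotation}[stheorem]{Notation}

\newcommand{\IN}{\mathbb{N}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title{Constant automorphic word maps and an application to compact torsion groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study finite $p$-groups and pro-$p$ groups on which several automorphic word maps are constant at the same time. We bound the exponent of a normal subgroup $N$ of such a group whenever there are $4n$ cosets of $N$, consisting of solutions of $x^n=1$, such that every choice of representatives generates a subgroup of bounded order. As an application, we answer a long-standing question: every compact Hausdorff torsion group has finite exponent. We also show that every profinite Engel group is $k$-Engel for some $k$.
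\end{abstract}

\section{Introduction}\label{sec1}

\subsection{Motivation and main results}

A word map with a large fiber puts strong restrictions on a finite group. To pass such a hypothesis to a normal subgroup, Bors \cite{Bor17} studied \emph{automorphic word maps}, in which each letter of the word is twisted by an automorphism. He used them to rule out large alternating groups and classical groups of large rank as composition factors. Larsen and Shalev \cite{LS18} then bounded the orders of all nonabelian composition factors. These results say nothing about $p$-groups, where even constant automorphic word maps are poorly understood; see \cite{KOTVW} for a recent account.

One of the oldest problems of this kind concerns compact torsion groups. Such a group $G$ is profinite, and it is covered by the fibers of $1$ under the word maps $x\mapsto x^n$. By Baire's theorem, one of these fibers contains a coset $Ng$ of an open normal subgroup $N$. If $\alpha(x)=gxg^{-1}$, this means that the automorphic word map
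\begin{equation}\label{normEq}
x\mapsto x\,\alpha(x)\cdots\alpha^{n-1}(x)
\end{equation}
is identically $1$ on $N$. The problem is whether $G$ must have finite exponent. It goes back at least to Hewitt and Ross \cite[\S28]{HR70}; see also \cite[Section 4.8]{RZ10}.

Herfort \cite{Her79} showed that only finitely many primes divide the orders of the elements of $G$. Wilson \cite{Wil83} showed that $G$ has a finite series whose factors are pro-$p$ groups or Cartesian powers of finite simple groups. Zelmanov \cite{Zel92} then proved that $G$ is locally finite. Finite exponent was known in special cases, for instance for solvable groups and, by work of Khukhro, when the number $n$ in (\ref{normEq}) is a prime \cite{Khu93}. The latter case rests on a bound for the nilpotency class of boundedly generated finite $p$-groups with a splitting automorphism of order $p$. For prime powers, even the derived length is unbounded, as Yang \cite{Yan26} recently showed.

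We settle the problem in general.

\begin{stheorem}\label{torsionTheo}
Every compact Hausdorff torsion group has finite exponent.
\end{stheorem}

A group is \emph{Engel} if for any two elements $x,y$ there is a $k$ such that $[x,y,\ldots,y]=1$, with $k$ entries $y$. It is \emph{$k$-Engel} if the same $k$ works for all pairs. Wilson and Zelmanov \cite{WZ92} proved that profinite Engel groups are locally nilpotent. Our method makes this uniform as well.

\begin{stheorem}\label{engelTheo}
In a profinite Engel group, the subgroups generated by two elements have bounded nilpotency class. In particular, the group is $k$-Engel for some $k$.
\end{stheorem}

\subsection{Main ideas and overview of the paper}

We use Bors's notion, except that we do not require the word to be reduced.

\begin{sdefinition}
An \emph{automorphic word map} in $r$ variables on a group $K$ is a map $K^r\to K$ of the form
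\[
(y_1,\ldots,y_r)\mapsto\alpha_1(y_{\iota(1)})^{\epsilon_1}\cdots\alpha_l(y_{\iota(l)})^{\epsilon_l},
\]
where $\iota(i)\in\{1,\ldots,r\}$, $\epsilon_i=\pm1$, and the $\alpha_i$ are automorphisms of $K$. If $K$ is profinite, the $\alpha_i$ are assumed continuous.
\end{sdefinition}

The constancy of the single map (\ref{normEq}) does not bound the exponent of $N$, as the dihedral $2$-groups show. We therefore work with many cosets at once. By Zelmanov's theorem and a second application of Baire's theorem, the following quantitative statement implies Theorem \ref{torsionTheo}.

\begin{stheorem}\label{mainTheo}
Let $n$ be a power of a prime $p$, let $d=4n$, and let $m\geq1$. There is a number $e=e(n,m)$ with the following property. Let $G$ be a finite $p$-group or a pro-$p$ group, $N$ a closed normal subgroup of $G$, and $g_1,\ldots,g_d\in G$. Suppose that every tuple $(t_1,\ldots,t_d)\in g_1N\times\cdots\times g_dN$ satisfies
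\[
t_1^n=\cdots=t_d^n=1\qquad\text{and}\qquad|\langle t_1,\ldots,t_d\rangle|\leq m.
\]
Then $N$ has exponent at most $e$.
\end{stheorem}

For example, take a presentation $\langle X_1,\ldots,X_d\mid w_1,\ldots,w_s\rangle$ of a group of order $m$, with all the $X_j^n$ among the relators. The hypothesis holds if the $s$ automorphic word maps $x\mapsto w_i(x_1g_1,\ldots,x_dg_d)$ on $N$ are identically $1$. It is essential for the application that $d$ does not depend on $m$.

The idea of the proof is as follows. One may assume that all the tuples $t$ generate copies of one finite $p$-group. A nontrivial central element of that group then gives a word $z(t)$ that commutes with every entry of $t$. We show that the values $z(t)$, for tuples sharing one fixed entry, generate a group of nilpotency class less than $n$. Since there are $4n$ entries, the pigeonhole principle gives a nontrivial commutator $c$ in such values that commutes with every element obtained from it by conjugating in at most four coordinates. Conjugating $c$ itself means conjugating in all coordinates, but in the associated Lie ring this is approximated well enough by changes of four coordinates at a time. As a result $c$ gives a sandwich element, and a theorem of Kostrikin and Zelmanov applies.

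The paper is arranged as follows.
\begin{enumerate}
\item Section \ref{sec2} contains a collection lemma for automorphic word maps and a criterion for sandwich elements.
\item In Section \ref{sec3}, we prove a finiteness theorem for finitely generated pro-$p$ groups, Theorem \ref{localTheo}. This is the core of the paper.
\item In Section \ref{sec4}, we deduce Theorems \ref{mainTheo}, \ref{torsionTheo} and \ref{engelTheo}.
\item Section \ref{sec5} contains a further consequence and two questions.
\end{enumerate}

\subsection{Notation}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. Longer commutators are left-normed. The symbol $\langle\cdots\rangle$ denotes the abstract subgroup generated. For a profinite group $K$, finite generation is meant topologically, $\gamma_i(K)$ is the $i$-th term of the closed lower central series, and $\Phi(K)$ is the Frattini subgroup. The associated Lie ring is
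\[
L(K)=\bigoplus_{i\geq1}\gamma_i(K)/\gamma_{i+1}(K).
\]
An infinite pro-$p$ group is \emph{just infinite} if all its nontrivial closed normal subgroups are open.

Let $G$ be a profinite group and $U$ an open normal subgroup. A \emph{box} is a set of the form $g_1U\times\cdots\times g_rU$. A \emph{$U$-section} of $G$ is an abelian group $A/B$, where $B\leq A\leq U$ are closed normal subgroups of $G$. We write it additively and regard it as a left $G$-module, with $g$ acting by $a\mapsto gag^{-1}$. It is \emph{elementary} if it is annihilated by the prime $p$ under consideration.

A \emph{word map with constants} is a map given by a fixed product of variables, their inverses and elements of $G$.

We will repeatedly use that a nonempty open subset of $G^r$ is a Baire space. For each $m$, the tuples generating a subgroup of order at most $m$ form a closed subset of $G^r$. The same holds for the tuples generating a nilpotent subgroup of class at most $m$.

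\section{Two lemmas on automorphic word maps}\label{sec2}

Let $K$ be a closed normal subgroup of a profinite group $G$, and let $f:K^r\to G$ be a word map with constants such that $f(1,\ldots,1)=1$. Moving all constants to the right exhibits $f$ as an automorphic word map on $K$, whose automorphisms are conjugations by elements of $G$. This is the rewriting used in \cite[Section 2]{Bor17}, and we apply it without further comment.

Our first lemma is a weighted form of Higman's lemma from commutator calculus. The proof uses the cube groups of Host and Kra, as in \cite[Appendix E]{GT10}.

\begin{lemma}\label{collectionLem}
Let $f$ be an automorphic word map in $r$ variables on a profinite group $K$. Let $e,e_1,\ldots,e_r$ be positive integers, and let $y=(y_1,\ldots,y_r)$ with $y_j\in\gamma_{e_j}(K)$. For $S\subseteq\{1,\ldots,r\}$, set $e(S)=\sum_{j\in S}e_j$, and let $y_S$ be obtained from $y$ by replacing the entries outside $S$ with $1$. If $f(y_S)=1$ whenever $e(S)<e$, then $f(y)\in\gamma_e(K)$.
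\end{lemma}

\begin{proof}
We work in the group of all functions from the power set of $\{1,\ldots,r\}$ to $K$, with pointwise multiplication. For a nonempty set $T$ and $g\in K$, let $g^{[T]}$ be the function with value $g$ on the supersets of $T$ and value $1$ elsewhere. Put
\[
\Gamma_T=\{g^{[T]}\mid g\in\gamma_{e(T)}(K)\}.
\]
We have $[g^{[T]},h^{[T']}]=[g,h]^{[T\cup T']}$ and $e(T\cup T')\leq e(T)+e(T')$. Hence $[\Gamma_T,\Gamma_{T'}]\leq\Gamma_{T\cup T'}$.

List the nonempty subsets as $T_1,\ldots,T_s$, in order of nondecreasing size. If $i<l$, then $T_i\cup T_l$ occurs in this list at position $l$ or later. By downward induction on $i$, the product $\Gamma_{T_i}\Gamma_{T_{i+1}}\cdots\Gamma_{T_s}$ is therefore a subgroup, because its first factor normalizes the product of the others.

A letter $\alpha(y_j)^{\pm1}$ of $f$, viewed as a function of $S$, belongs to $\Gamma_{\{j\}}$. So the function $S\mapsto f(y_S)$ belongs to $\Gamma_{T_1}\cdots\Gamma_{T_s}$. That is, there are elements $g_T\in\gamma_{e(T)}(K)$ such that
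\[
f(y_S)=\prod_{\emptyset\neq T\subseteq S}g_T\qquad\text{for all }S,
\]
with the factors in the order of the list. By the hypothesis and induction on $|S|$, we have $g_S=1$ whenever $e(S)<e$. All other $g_T$ lie in $\gamma_e(K)$, and hence so does $f(y)$.
\end{proof}

\begin{definition}
An element $a$ of a Lie ring $L$ is a \emph{sandwich} if $[a,[a,y]]=0$ and $[a,[y,[a,y']]]=0$ for all $y,y'\in L$.
\end{definition}

By the Jacobi identity, if the first condition holds, then the second is equivalent to $[[a,y],[a,y']]=0$ for all $y,y'\in L$.

\begin{lemma}\label{sandwichLem}
Let $K$ be a closed normal subgroup of a profinite group $G$, and let $c\in K$. Suppose that there is a word map with constants $\kappa:K^d\to G$ such that
\begin{enumerate}
\item $\kappa(u,\ldots,u)=c^u$ for all $u\in K$, and
\item $\kappa(x)$ and $\kappa(x')$ commute whenever $x$ and $x'$ differ in at most four coordinates.
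\end{enumerate}
Then the image of $c$ in $K/\gamma_2(K)$ is a sandwich of $L(K)$.
\end{lemma}

\begin{proof}
Write $\gamma_i=\gamma_i(K)$. By linearity and anticommutativity, it suffices to show that
\begin{equation}\label{sandwichEq}
[c,[c,u]]\in\gamma_{i+3}\qquad\text{and}\qquad[[c,u],[c,u']]\in\gamma_{i+l+3}
\end{equation}
whenever $1\leq i\leq l$, $u\in\gamma_i$ and $u'\in\gamma_l$. Note that $\kappa(1,\ldots,1)=c$.

The automorphic word map $f(x)=[c,\kappa(x)]$ takes the value $1$ if at most four entries of $x$ are nontrivial. Apply Lemma \ref{collectionLem} to the tuple $(u,\ldots,u)$, with all $e_j$ equal to $i$ and $e=5i$. This gives
\[
[c,[c,u]]=[c,c^u]\in\gamma_{5i}\leq\gamma_{i+3}.
\]

Next consider the automorphic word map
\[
f(x,x')=[c^{-1}\kappa(x),\,c^{-1}\kappa(x')]
\]
in $2d$ variables. It takes the value $1$ if all entries of $x'$ are trivial. It also takes the value $1$ if at most four of the $2d$ entries are nontrivial, since then $c$, $\kappa(x)$ and $\kappa(x')$ commute pairwise. Set $x_j=u$, with weight $i$, and $x'_j=u'$, with weight $l$, for all $j$. A set of variables of total weight less than $l+4i$ either contains no $x'_j$ or has at most four members. So Lemma \ref{collectionLem} gives
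\[
[[c,u],[c,u']]\in\gamma_{l+4i}\leq\gamma_{i+l+3}.
\]
This proves (\ref{sandwichEq}).
\end{proof}

\section{On finitely generated pro-$p$ groups with many finite subgroups}\label{sec3}

\subsection{The sandwich theorem and the main result of this section}

We will use the following theorem of Kostrikin and Zelmanov \cite{ZK90}, which holds in every characteristic.

\begin{stheorem}\label{kzTheo}
A Lie algebra over a field that is generated by finitely many sandwiches is nilpotent.\qed
\end{stheorem}

Our aim in this section is the following result.

\begin{stheorem}\label{localTheo}
Let $n$ be a power of a prime $p$, let $d=4n$, and let $P$ be a finitely generated pro-$p$ group. Suppose that there is a nonempty open set $\Omega\subseteq P^d$ such that every $(t_1,\ldots,t_d)\in\Omega$ generates a finite subgroup and satisfies $t_1^n=\cdots=t_d^n=1$. Then $P$ is finite.
\end{stheorem}

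\subsection{Reduction to a just infinite group}

Suppose that $P$ is infinite. Like every infinite finitely generated pro-$p$ group, $P$ has a just infinite quotient $J$. The image of $\Omega$ in $J^d$ is open and inherits the hypothesis. We fix $J$ for the rest of this section and work towards a contradiction.

\begin{slemma}\label{rigidLem}
There is a box $\T=g_1U\times\cdots\times g_dU$ in $J^d$ with the following properties.
\begin{enumerate}
\item The group $Q=\langle g_1,\ldots,g_d\rangle$ is finite and nontrivial, and $g_j^n=1$ for all $j$.
\item For every $t\in\T$, there is a homomorphism $\theta_t:Q\to J$ with $\theta_t(g_j)=t_j$ for all $j$.
\end{enumerate}
\end{slemma}

\begin{proof}
By Baire's theorem, the image of $\Omega$ contains a nonempty open set $\Omega'$ on which the order of the generated subgroup is bounded. Choose $(g_1,\ldots,g_d)\in\Omega'$ for which this order is maximal, and let $Q$ be the subgroup generated. Choose an open normal subgroup $U$ so small that $Q\cap U=1$ and $\T\subseteq\Omega'$.

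For $t\in\T$, the group $\langle t_1,\ldots,t_d\rangle$ has order at most $|Q|$ and maps onto $QU/U\cong Q$, with $t_j$ mapping to $g_j$. This map is therefore an isomorphism, and we take $\theta_t$ to be its inverse. If $Q$ were trivial, then $\T$ would consist of a single tuple, and $J$ would be finite.
\end{proof}

\begin{snotation}
We fix $\T$, $U$ and $Q$ as in Lemma \ref{rigidLem}, and a nontrivial element $z$ of the center of the finite $p$-group $Q$. For $t\in\T$, we put $z(t)=\theta_t(z)$.
\end{snotation}

Writing $z$ as a word in the $g_j$, we see that $t\mapsto z(t)$ is the restriction of a word map. In particular, $z(t)\in zU$. Moreover, $z(t)$ commutes with each of $t_1,\ldots,t_d$.

\subsection{First part of the proof of Theorem \ref{localTheo}: Abelian sections}

\begin{slemma}\label{cocycleLem}
Let $V$ be a $U$-section of $J$. Then the following hold.
\begin{enumerate}
\item $(z(t)-1)V\subseteq(t_j-1)V$ for all $t\in\T$ and all $j$.
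\item $n|Q|\cdot V=0$.
\end{enumerate}
\end{slemma}

\begin{proof}
Write $V=A/B$, fix $t\in\T$, and let $Q$ act on $V$ through $\theta_t$. For any $a_1,\ldots,a_d\in A$, the tuple $t'=(a_1t_1,\ldots,a_dt_d)$ lies in $\T$. For $q\in Q$, the element $\theta_{t'}(q)\theta_t(q)^{-1}$ lies in $A$; let $f(q)$ be its image in $V$. Then
\begin{equation}\label{cocycleEq}
f(qq')=f(q)+qf(q')\qquad(q,q'\in Q),
\end{equation}
and $f(g_j)$ is the image of $a_j$. Thus there are cocycles $Q\to V$ with arbitrarily prescribed values on $g_1,\ldots,g_d$.

For (1): Given $a\in V$, choose a cocycle with $f(g_j)=a$. Applying (\ref{cocycleEq}) to both sides of $zg_j=g_jz$, we obtain $(z-1)a=(g_j-1)f(z)$.

For (2): Given $a\in V$, choose a cocycle with $f(g_1)=a$ and $f(g_2)=0$. Put $v=\sum_{q'\in Q}f(q')$. Summing (\ref{cocycleEq}) over $q'$ gives $|Q|f(q)=(1-q)v$ for all $q$. Hence $|Q|a=(1-g_1)v$ and $g_2v=v$. Now choose a second cocycle $f'$ with $f'(g_2)=v$. Then
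\[
0=f'(g_2^n)=(1+g_2+\cdots+g_2^{n-1})v=nv,
\]
and so $n|Q|a=0$.
\end{proof}

\begin{slemma}\label{faithfulLem}
The following hold.
\begin{enumerate}
\item No nontrivial closed normal subgroup of $J$ is nilpotent.
\item Only the identity element of $J$ acts trivially on every elementary $U$-section.
\end{enumerate}
\end{slemma}

\begin{proof}
For (1): Otherwise, as $J$ is just infinite, there is a nilpotent open normal subgroup $R\leq U$. The $U$-section $R/\gamma_2(R)$ is finitely generated, and it has finite exponent by Lemma \ref{cocycleLem}(2). So it is finite. A nilpotent pro-$p$ group with finite abelianization is finite, which contradicts the fact that $J$ is infinite.

For (2): The elements in question form a closed normal subgroup $C$. Suppose that $C\neq1$, so that $R=C\cap U$ is open. Write $n|Q|=p^b$, and consider the $U$-section
\[
V=\gamma_{b+1}(R)/\gamma_{2b+2}(R).
\]
The group $R$ acts trivially on each $p^iV/p^{i+1}V$, and $p^bV=0$ by Lemma \ref{cocycleLem}(2). Therefore $\gamma_{2b+1}(R)\leq\gamma_{2b+2}(R)$. In a pro-$p$ group this forces $\gamma_{2b+1}(R)=1$, contrary to (1).
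\end{proof}

\subsection{Second part of the proof of Theorem \ref{localTheo}: Construction of a sandwich}

\begin{snotation}
For $I\subseteq\{1,\ldots,d\}$ and $t\in\T$, let $\T(I,t)$ be the set of $s\in\T$ with $s_j=t_j$ for all $j\in I$, and put
\[
E(I,t)=\langle z(s)^{-1}z(s')\mid s,s'\in\T(I,t)\rangle\leq U.
\]
\end{snotation}

The point of the next lemma is that the bound does not involve $|Q|$.

\begin{slemma}\label{classLem}
The following hold.
\begin{enumerate}
\item If $I\neq\emptyset$, then $E(I,t)$ is nilpotent of class at most $n-1$.
\item There are $I$ and $t$ with $|I|=d-1$ and $E(I,t)\neq1$.
\end{enumerate}
\end{slemma}

\begin{proof}
For (1): Fix $j\in I$, let $V$ be an elementary $U$-section, and put $V_i=(t_j-1)^iV$. Since $n$ is a power of $p$, we have $(t_j-1)^n=t_j^n-1=0$ on $V$. Thus
\[
V=V_0\geq V_1\geq\cdots\geq V_n=0.
\]
Let $s\in\T(I,t)$. Then $z(s)$ commutes with $s_j=t_j$, and Lemma \ref{cocycleLem}(1), applied to $s$, gives
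\[
(z(s)-1)V_i=(t_j-1)^i(z(s)-1)V\subseteq V_{i+1}.
\]
So $E(I,t)$ preserves this series of length $n$ and acts trivially on its factors. It follows that every commutator of weight $n$ in elements of $E(I,t)$ acts trivially on $V$. As $V$ was arbitrary, all these commutators are trivial by Lemma \ref{faithfulLem}(2).

For (2): Otherwise $z(t)$ does not change when one coordinate of $t$ is changed, so it is constant on $\T$. Then $z^u=z(g_1^u,\ldots,g_d^u)=z$ for all $u\in U$. Hence $z$ acts trivially on every $U$-section, contrary to Lemma \ref{faithfulLem}(2).
\end{proof}

\begin{sproposition}\label{kappaProp}
There are a nontrivial element $c\in U$ and a word map with constants $\kappa:U^d\to J$ such that
\begin{enumerate}
\item $\kappa(u,\ldots,u)=c^u$ for all $u\in U$, and
\item $\kappa(x)$ and $\kappa(x')$ commute whenever $x$ and $x'$ differ in at most four coordinates.
\end{enumerate}
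\end{sproposition}

\begin{proof}
For $1\leq a\leq d-1$, let $k(a)$ be the largest nilpotency class of a group $E(I,t)$ with $|I|\geq a$ and $t\in\T$. This function is nonincreasing, and by Lemma \ref{classLem} its values lie in $\{1,\ldots,n-1\}$. Hence two consecutive terms among the $n$ numbers
\[
k(1),\ k(5),\ \ldots,\ k(4n-3)
\]
are equal. Say $k(a)=k(a+4)=k$.

Choose $I$ and $t$ such that $|I|\geq a+4$ and $E(I,t)$ has class $k$. Some left-normed commutator of weight $k$ in the generators of $E(I,t)$ is nontrivial. So there are tuples $r^{(1)},s^{(1)},\ldots,r^{(k)},s^{(k)}\in\T(I,t)$ with
\[
c:=\big[z(r^{(1)})^{-1}z(s^{(1)}),\ \ldots,\ z(r^{(k)})^{-1}z(s^{(k)})\big]\neq1.
\]
(For $k=1$, the bracket stands for its only entry.) Note that $c\in U$.

For $s\in\T$ and $x\in U^d$, put $s*x=(s_1^{x_1},\ldots,s_d^{x_d})$. This tuple lies in $\T$ because $U$ is normal. Define
\[
\kappa(x)=\big[z(r^{(1)}*x)^{-1}z(s^{(1)}*x),\ \ldots,\ z(r^{(k)}*x)^{-1}z(s^{(k)}*x)\big].
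\]
Since $s\mapsto z(s)$ is given by a word, $\kappa$ is a word map with constants and satisfies (1).

Suppose that $x$ and $x'$ differ in at most four coordinates, and let $I'=\{j\in I\mid x_j=x'_j\}$. Then $|I'|\geq a$. All the tuples occurring in the definitions of $\kappa(x)$ and $\kappa(x')$ belong to $\T(I',t*x)$. Hence $\kappa(x)$ and $\kappa(x')$ are commutators of weight $k$ in elements of $E(I',t*x)$. This group has class at most $k(a)=k$, so both elements lie in its center. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{localTheo}]
Take $c$ as in Proposition \ref{kappaProp}, and let $K\leq U$ be the smallest closed normal subgroup of $J$ containing $c$. Since $J$ is just infinite, $K$ is open, and hence finitely generated. The conjugates of $c$ in $J$ span the finite group $K/\Phi(K)$, so finitely many of them generate $K$ topologically.

By Lemma \ref{sandwichLem}, the image of $c$ in $K/\gamma_2(K)$ is a sandwich of $L=L(K)$. The same is true for each conjugate of $c$, because $J$ acts on $L$ by automorphisms. Thus the $\IF_p$-Lie algebra $L/pL$ is generated by finitely many sandwiches. By Theorem \ref{kzTheo}, it is nilpotent.

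Consequently, for large $i$, the abelian pro-$p$ group $L_i=\gamma_i(K)/\gamma_{i+1}(K)$ satisfies $L_i=pL_i$, and so it is trivial. Therefore $K$ is nilpotent. This contradicts Lemma \ref{faithfulLem}(1).
\end{proof}

\section{Proofs of the main results}\label{sec4}

\subsection{Proofs of Theorems \ref{mainTheo} and \ref{torsionTheo}}

\begin{proof}[Proof of Theorem \ref{mainTheo}]
Suppose that no such number $e$ exists. Then there are data $(G_i,N_i,g_{1,i},\ldots,g_{d,i})$, $i\in\IN$, satisfying the hypothesis, and elements $y_i\in N_i$ of (possibly infinite) order greater than $i$. In the pro-$p$ group $\prod_iG_i$, put $g_j=(g_{j,i})_i$ and $y=(y_i)_i$. Let $P$ be the closure of $\langle g_1,\ldots,g_d,y\rangle$, and let $P_0=P\cap\prod_iN_i$. The group $P$ is infinite, since $y$ has infinite order.

Let $t\in\Omega:=g_1P_0\times\cdots\times g_dP_0$. Then $t_j^n=1$ for all $j$, and $\langle t_1,\ldots,t_d\rangle$ embeds in a product of groups of order at most $m$. A finitely generated group has only finitely many normal subgroups of index at most $m$, so $\langle t_1,\ldots,t_d\rangle$ is finite.

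In particular, $\langle g_1,\ldots,g_d\rangle$ is finite. As $y\in P_0$, we get $P=\langle g_1,\ldots,g_d\rangle P_0$. Hence $P_0$ is open in $P$, and $\Omega$ is open in $P^d$. By Theorem \ref{localTheo}, $P$ is finite, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsionTheo}]
We use three known facts.
\begin{itemize}
\item A compact Hausdorff torsion group is profinite \cite[Theorem 28.20]{HR70}.
\item Only finitely many primes divide the orders of the elements of a profinite torsion group (\cite{Her79}; this also follows from \cite[Theorem 1]{Wil83}).
\item A torsion pro-$p$ group is locally finite \cite{Zel92}.
\end{itemize}
Every element of finite order is a product of commuting elements of prime power order, and each of these lies in a Sylow subgroup. The Sylow $p$-subgroups of a profinite group are conjugate. So by the first two facts, it suffices to treat a torsion pro-$p$ group $G$.

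By Baire's theorem, there are a power $n$ of $p$ and a nonempty open set $X\subseteq G$ such that $x^n=1$ for all $x\in X$. Put $d=4n$. By the third fact, every tuple in $X^d$ generates a finite subgroup. Applying Baire's theorem to $X^d$, we find a number $m$ and a box $g_1N\times\cdots\times g_dN\subseteq X^d$ all of whose tuples generate subgroups of order at most $m$. By Theorem \ref{mainTheo}, $N$ has finite exponent. Since $N$ is normal of finite index, so does $G$.
\end{proof}

\subsection{Proof of Theorem \ref{engelTheo}}

We first need a statement about abstract groups.

\begin{slemma}\label{unipotentLem}
For every $c\geq1$ there is an $e\geq1$ with the following property. Let $V$ be an abelian normal subgroup of a group $H$, and let $a,b\in H$. If $\langle av,bv'\rangle$ is nilpotent of class at most $c$ for all $v,v'\in V$, then $(a-1)^e$ annihilates the $H$-module $V$.
\end{slemma}

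\begin{proof}
Suppose not. Taking the Cartesian product of a sequence of counterexamples, we find $H,V,a,b$ satisfying the hypothesis, and an element $v_0\in V$ that is annihilated by no power of $a-1$. Replace $H$ with $\langle a,b,v_0\rangle$, and $V$ with the normal closure of $v_0$ in this group. Then $H=\langle a,b\rangle V$ is finitely generated and solvable, but not nilpotent. Such a group has a finite quotient that is not nilpotent \cite[15.5.3]{Rob96}. So we may assume that $H$ is finite and not nilpotent.

Since $H/V$ is nilpotent, some chief factor $A/B$ of $H$ with $A\leq V$ is not central. Passing to $\langle a,b\rangle A/B$, we may assume that $V$ is a noncentral minimal normal subgroup of $H=\langle a,b\rangle V$.

Each group $\langle av,bv'\rangle$ is now a nilpotent, and hence proper, supplement of $V$. It is therefore a complement of $V$ and a maximal subgroup of $H$. It is not normal, as $V$ is not central. Thus it is nilpotent and self-normalizing. By Carter's theorem \cite[Section 9.5]{Rob96}, all such subgroups of a finite solvable group are conjugate, so there are at most $|V|$ of them. But a complement contains only one element of each coset of $V$, so different pairs $(v,v')$ give different complements. Hence $|V|^2\leq|V|$, a contradiction.
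\end{proof}

\begin{proof}[Proof of Theorem \ref{engelTheo}]
Let $G$ be a profinite Engel group. Call a box \emph{nilpotent} if its tuples generate nilpotent subgroups of bounded class. By \cite[Theorem 5]{WZ92}, $G$ is locally nilpotent. So by Baire's theorem, every nonempty open subset of any $G^r$ contains a nilpotent box.

Fix a nilpotent box $aN\times bN$, with class bound $c$. The group $G$ is the Cartesian product of its Sylow subgroups $G_p$. If $p$ does not divide $|G:N|$, then our box projects onto $G_p\times G_p$, so the two-generator subgroups of $G_p$ have class at most $c$. Only finitely many primes remain, and we may assume that $G$ is a pro-$p$ group.

Take $e$ from Lemma \ref{unipotentLem}, let $n\geq e$ be a power of $p$, and put $d=4n$. We can choose an open normal subgroup $N_1\leq N$ and nilpotent boxes
\[
g_1N_1\times\cdots\times g_dN_1\subseteq(aN)^d\qquad\text{and}\qquad h_iN_1\times h'_iN_1\quad(1\leq i\leq|G:N|),
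\]
where the $h_i$ represent all cosets of $N$ in $G$.

Suppose that there are pairs $(x_k,y_k)$, $k\in\IN$, generating subgroups whose classes tend to infinity. Passing to a subsequence, we may assume that the cosets $x_kN_1$ and $y_kN_1$ do not depend on $k$. Embed $G$ diagonally in $G^{\IN}$, and let $P\leq G^{\IN}$ be topologically generated by the sequences $(x_k)_k$ and $(y_k)_k$ and the elements $a,b,g_j,h_i,h'_i$. Then $P$ is finitely generated and not nilpotent.

All elements of $P$ are constant modulo $N_1$. Hence $P_0=P\cap N^{\IN}$ and $P_1=P\cap N_1^{\IN}$ are open in $P$, and $P=\bigcup_ih_iP_0$. The boxes $aP_0\times bP_0$, $\prod_jg_jP_1$ and $h_iP_1\times h'_iP_1$ are nilpotent, with the same class bounds as in $G$. By Lemma \ref{unipotentLem}, there is an $e'$ such that on every $P_1$-section of $P$,
\begin{equation}\label{unipotentEq}
(t-1)^e=0\ \text{ for all }t\in aP_0,\qquad(h_i-1)^{e'}=0\ \text{ for all }i.
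\end{equation}

We first show that $P$ has finite rank. Let $C$ be the subgroup of $P$ acting trivially on all elementary $P_1$-sections. By (\ref{unipotentEq}), $t^n\in C$ for all $t\in aP_0$. Modulo $C$, each tuple in $\prod_jg_jP_1$ thus consists of elements of order dividing $n$. The nilpotent group that they generate is finite. By Theorem \ref{localTheo}, $P/C$ is finite.

Let $D_m=\prod_{ip^j\geq m}\gamma_i(R)^{p^j}$ be the dimension subgroups of the open normal subgroup $R=C\cap P_1$. Since $D_2/\Phi(D_2)$ is an elementary $P_1$-section, we have
\[
\gamma_3(R)\leq\Phi(D_2)\leq D_4.
\]
It follows that $\gamma_m(R)\leq D_{m+1}$ for all $m\geq3$. If in addition $p\nmid m$, then $D_m=\gamma_m(R)D_{m+1}=D_{m+1}$. A finitely generated pro-$p$ group with two equal consecutive dimension subgroups has finite rank \cite[Theorem 11.4]{DDMS}.

We may now use the theory of uniform groups \cite[Chapter 4]{DDMS}. The group $P$ has an open normal uniform subgroup $W\leq P_1$, and acts linearly by conjugation on the additive group $(W,+)\cong\IZ_p^r$. For each $l$, the $P_1$-section $W^{p^l}/W^{p^{2l}}$ is isomorphic to $(W,+)/p^l(W,+)$ as a $P$-module. So (\ref{unipotentEq}) also holds on $(W,+)$.

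Let $\mathbf P$ be the Zariski closure of the image of $P$ in $\GL_r(\overline{\IQ}_p)$. In characteristic $0$, the unipotent elements of a linear algebraic group lie in its identity component. The coset $aP_0$ and the $h_i$ together generate $P$, so $\mathbf P$ is connected. Hence the image of the finite-index subgroup $P_0$ is dense in $\mathbf P$, and so is the image of $aP_0$. By (\ref{unipotentEq}), all elements of $\mathbf P$ are unipotent.

If $r>0$, then by Kolchin's theorem the fixed points of $P$ in $(W,+)$ form a nonzero isolated sublattice $Z$. This is a central subgroup of $P$, and $W/Z$ is uniform with additive group $(W,+)/Z$. Repeating the argument, we see that $W$ lies in the $r$-th term of the upper central series of $P$. As $P/W$ is a finite $p$-group, $P$ is nilpotent, a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec5}

Combined with the positive solution of the restricted Burnside problem, Theorem \ref{torsionTheo} shows that a compact Hausdorff torsion group is \emph{uniformly} locally finite: for every $r$, its $r$-generator subgroups have bounded order.

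The bound $e(n,m)$ in Theorem \ref{mainTheo} comes from a compactness argument, and we have no estimate for it. Nor have we tried to optimize the number $4n$. The dihedral pro-$2$ group shows that one coordinate is not enough in Theorem \ref{localTheo}. On the other hand, the proof of Lemma \ref{cocycleLem}(2) needs only two.

\begin{question}
Let $P$ be a finitely generated pro-$p$ group in which all pairs from some nonempty open subset of $P^2$ generate finite subgroups. Must $P$ be finite?
\end{question}

Finally, our argument uses automorphic word maps that are constant, whereas \cite{Bor17} and \cite{LS18} only need a fiber of positive proportion. We do not know whether Theorem \ref{mainTheo} holds under the corresponding weaker hypothesis.

\begin{question}
Let $n$ be a power of $p$, and let $G$ be a finite $p$-group. Suppose that at least $\rho|G|^{4n}$ tuples in $G^{4n}$ consist of solutions of $x^n=1$ and generate a subgroup of order at most $m$. Is the exponent of $G$ bounded in terms of $n$, $m$ and $\rho>0$?
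\end{question}

\begin{thebibliography}{99}

\bibitem{Bor17}
A.~Bors, Fibers of automorphic word maps and an application to composition factors, \emph{J. Group Theory} \textbf{20} (2017), 1103--1134.

\bibitem{DDMS}
J.~D.~Dixon, M.~P.~F.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{GT10}
B.~Green and T.~Tao, Linear equations in primes, \emph{Ann. of Math.} \textbf{171} (2010), 1753--1850.

\bibitem{Her79}
W.~Herfort, Compact torsion groups and finite exponent, \emph{Arch. Math.} \textbf{33} (1979), 404--410.

\bibitem{HR70}
E.~Hewitt and K.~A.~Ross, \emph{Abstract harmonic analysis, Vol.~II}, Springer, 1970.

\bibitem{Khu93}
E.~I.~Khukhro, \emph{Nilpotent groups and their automorphisms}, de Gruyter, 1993.

\bibitem{KOTVW}
S.~Kionke, N.~Otmen, T.~Toti, M.~Vannacci and T.~Weigel, On probabilistic identities and coset identities in pro-$p$ groups, preprint (2025), arXiv:2507.19086.

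\bibitem{LS18}
M.~Larsen and A.~Shalev, Words, Hausdorff dimension and randomly free groups, \emph{Math. Ann.} \textbf{371} (2018), 1409--1427.

\bibitem{RZ10}
L.~Ribes and P.~Zalesskii, \emph{Profinite groups}, 2nd ed., Springer, 2010.

\bibitem{Rob96}
D.~J.~S.~Robinson, \emph{A course in the theory of groups}, 2nd ed., Springer, 1996.

\bibitem{Wil83}
J.~S.~Wilson, On the structure of compact torsion groups, \emph{Monatsh. Math.} \textbf{96} (1983), 57--66.

\bibitem{WZ92}
J.~S.~Wilson and E.~I.~Zelmanov, Identities for Lie algebras of pro-$p$ groups, \emph{J. Pure Appl. Algebra} \textbf{81} (1992), 103--109.

\bibitem{Yan26}
J.~Yang, Unbounded derived length for finite $p$-groups with a splitting automorphism, preprint (2026), arXiv:2611.38799.

\bibitem{Zel92}
E.~I.~Zelmanov, On periodic compact groups, \emph{Israel J. Math.} \textbf{77} (1992), 83--95.

\bibitem{ZK90}
E.~I.~Zelmanov and A.~I.~Kostrikin, A theorem on sandwich algebras, \emph{Trudy Mat. Inst. Steklov.} \textbf{183} (1990), 106--111.

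\end{thebibliography}

\end{document}
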